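\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\FF}{{\mathcal F}}
\DeclareMathOperator{\PM}{PM}
\DeclareMathOperator{\FPHP}{FPHP}
\DeclareMathOperator{\Sym}{Sym}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qn}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\begin{document}

\title[The bijective pigeonhole principle]{Switching networks and the size of algebraic proofs of the bijective pigeonhole principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The bijective pigeonhole principle with $m$ pigeons and $n$ holes is easy for polynomial calculus when $m-n$ is non-zero in the ground field. We study the remaining case. Let $q$ be the largest power of the characteristic dividing $m-n$. For $m=O(n)$ we show that refutations in polynomial calculus resolution have size $2^{\Omega(\min(q,n/\log n))}$, and that the optimal size is $n^{\Theta(q)}$ when $q\leq n^{1-\epsilon}$. Thus polynomial size refutations exist precisely when $q$ is bounded. The main tool is a routing principle, which carries degree lower bounds from complete graphs to sparse ones. We also determine the exact polynomial calculus degree for all $m$ and $n$ over every field.
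\end{abstract}

\maketitle

\section{Introduction and Motivation}

Polynomial calculus was introduced in 1996 \cite{cei}. It shows that a system of equations has no Boolean solution by deriving the polynomial $1$ from it, one operation at a time. Adding a variable for the negation of each variable gives polynomial calculus resolution (PCR) \cite{abrw}. The cost of a refutation is measured by its degree, or by its size, which is the number of monomials in it.

The standard test case is the pigeonhole principle, which denies that $m$ pigeons can be placed in $n<m$ holes without sharing. There are four versions, according as we do or do not require that each pigeon has only one hole (the functional axioms) and that each hole is used (the onto axioms); see \cite{raz02}. Without the onto axioms Razborov proved a linear degree bound \cite{raz98}, and the value $\lceil n/2\rceil+1$ was shown to be exact in large characteristic in \cite{ips}. Exponential size bounds for the basic and onto versions follow from work of Alekhnovich and Razborov \cite{ar}. The functional version was settled by Mik\v{s}a and Nordstr\"om \cite{mn}.

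The fourth version, with both sets of axioms, denies the existence of a bijection. For $m=n+1$ it is easy \cite{riis93}, as summing the axioms gives $m=n$. However in characteristic $p$ this is no contradiction when $p$ divides $m-n$. Write $q$ for the largest power of $p$ dividing $m-n$. Beame and Riis \cite{br} showed that degree in the weaker Nullstellensatz system grows with $q$. Very recently Riis \cite{riis26} has obtained linear degree bounds in polynomial calculus itself: his rectangle obstruction excludes degree $d$ when $d<q$ and $2d\leq n$.

These results leave open the size of PCR refutations. The usual passage from degree $d$ to size gives $\exp(\Omega(d^2/V))$ for a system in $V$ variables \cite{ips}, and this is a constant when $V=mn$. For the other three versions one first restricts to a sparse expander. But the method of \cite{ar,mn} gives bounds which are independent of the field, and so cannot apply to bijections. We know of no previous superpolynomial PCR lower bound for the bijective principle. The aim of this paper is to supply nearly optimal ones. We will
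\begin{enumerate}
\item show for $m=O(n)$ that the least PCR size is $n^{\Theta(q)}$ when $q\leq n^{1-\epsilon}$, and is always at least $2^{\Omega(\min(q,n/\log n))}$, which is optimal up to a factor $O(\log n)$ in the exponent (Theorem \ref{size});
\item construct bipartite graphs of bounded degree on $O(q\log q)$ vertices for which the principle has degree exactly $q$ (Theorem \ref{bounded});
\item show that on the complete graph the degree is exactly $\min(q,\lceil n/2\rceil+1)$ over every field (Theorem \ref{exact}).
\end{enumerate}
The first two are the main results. The lower bound in the third goes beyond that of Riis only when $n$ is odd, and then by one.

The paper is arranged as follows. After reviewing the necessary background, in Section \ref{models} we express degree bounds in terms of filtered algebras of functions, which can be multiplied together without loss of degree. In Section \ref{trans} we construct such an algebra for the complete graph. The point is that translating a weight by a multiple of $q$ cannot be detected in degree less than $q$, and that the remaining obstruction vanishes until we cross a wall of the dominant chamber.

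The central step is in Section \ref{routing}. Hard instances have been embedded in sparse graphs before, by fixing a path for every edge (see for example \cite{aur}). For the complete graph this needs $mn$ disjoint paths. We instead route only those edges which belong to the matching, and let their paths vary. We show that in a non-blocking network of the type introduced by Bassalygo and Pinsker \cite{bp} the complexes of disjoint routes have homology only in top degree, and deduce that the extra variables are of no help to a refutation. Our connectivity argument is modelled on that for chessboard complexes \cite{blvz}, whose homology was applied to pigeonhole degree bounds by Braun \cite{braun}.

In Section \ref{sparse} we use this to build hard sparse graphs, and in Section \ref{sizes} we place these at random inside the complete graph to obtain the size bounds.

\section{A review of polynomial calculus}\label{review}

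Fix a field $k$ of characteristic $p$. For a positive integer $\delta$ let $q(\delta)$ be the largest power of $p$ dividing $\delta$, with $q(\delta)=1$ if $p=0$. Logarithms are to base $2$, and none of our constants will depend on $k$.

Let $G$ be a bipartite graph, whose two classes of vertices we call \emph{pigeons} and \emph{holes}. Its \emph{defect} is the number of pigeons minus the number of holes. Matchings need not be perfect. The system $\PM(G)$ has a variable $x_e$ for each edge, and consists of the polynomials
\begin{equation}\label{quad}
x_e^2-x_e,\qquad x_ex_f\quad(e\neq f\text{ with a common vertex}),
\end{equation}
together with $\ell_v=1-\sum_{e\ni v}x_e$ for each vertex $v$. Omitting the $\ell_v$ for holes gives the system $\FPHP(G)$. The bijective pigeonhole principle is $\PM(K_{m,n})$, where $m>n\geq1$.

A \emph{derivation} is a sequence of polynomials, each of which is an axiom, a linear combination of two earlier ones, or a variable times an earlier one. It is a \emph{refutation} if it ends in $1$, and its \emph{degree} is the largest degree of a line. For a matching $\alpha$ put $x_\alpha=\prod_{e\in\alpha}x_e$. Using (\ref{quad}) we can reduce any polynomial to a combination of the $x_\alpha$ without increasing degree.

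In PCR we have further variables $\bar x_e$ and axioms $x_e+\bar x_e-1$. The standard clausal encoding of $\PM(G)$ replaces $\ell_v$ by $\prod_{e\ni v}\bar x_e$. Expanding one factor at a time and using (\ref{quad}), either of these can be derived from the other in polynomial size and in degree at most that of the vertex $v$. The \emph{size} of a refutation is the total number of monomials in its lines. We denote by $S(m,n)$ the least size of a PCR refutation of the clausal encoding of $\PM(K_{m,n})$.

The following bounds are well known; for the counting argument see \cite{riis93,br}.

\begin{lem}\label{upper}
If $G$ has defect $\delta>0$ then $\PM(G)$ has a refutation of degree at most $q(\delta)$. Further, with $q=q(m-n)$ we have
$$n+1\leq S(m,n)\leq\min\bigl((mn)^{O(q)},2^{O(n)}\bigr).$$
\end{lem}
\begin{proof}
Let $G$ have $m$ pigeons and $n$ holes. For each set $T$ of $q$ pigeons we can derive $\prod_{v\in T}(1-\ell_v)-1$ in degree $q$. Summing over $T$ and reducing gives $\sum_{|\alpha|=q}x_\alpha-\binom mq$. The same argument for holes gives $\sum_{|\alpha|=q}x_\alpha-\binom nq$. As $(1+t)^m=(1+t)^n(1+t^q)^{\delta/q}$ in $k[t]$, the difference is $\delta/q\neq0$. This refutation has size $(mn)^{O(q)}$.

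The bound $2^{O(n)}$ holds already for resolution and the basic principle with $n+1$ pigeons \cite{bup}, and PCR simulates resolution \cite{abrw}. Finally, any $n$ pigeons can be matched with all of the holes, so a refutation uses at least $n+1$ pigeon axioms.
\end{proof}

We say that $G$ is an \emph{$(s,c)$-boundary expander} if for each set $T$ of at most $s$ pigeons there are at least $c|T|$ holes with exactly one neighbour in $T$. We will need the following result of Mik\v{s}a and Nordstr\"om \cite{mn}.

\begin{thm}\label{mnthm}
If $G$ is an $(s,c)$-boundary expander in which all pigeons have degree at most $\Delta$, then over any field every refutation of the clausal encoding of $\FPHP(G)$ has degree greater than $cs/(2\Delta)$.
\end{thm}

\section{Models of bounded degree}\label{models}

It will be convenient to have a description of degree lower bounds which does not refer to a particular set of variables. For a finite set $\Omega$ let $k^\Omega$ be the algebra of functions from $\Omega$ to $k$.

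\begin{defn}
Let $d\geq1$. A \emph{$d$-frame} is a finite set $\Omega$ with subspaces $B_0\subseteq B_1\subseteq\cdots$ and $J\subseteq B_d$ of $k^\Omega$ such that
$$1\in B_0,\qquad B_iB_j\subseteq B_{i+j},\qquad 1\notin J,\qquad B_1(J\cap B_{d-1})\subseteq J.$$
A \emph{matching of $G$ over the frame} assigns to each $\omega\in\Omega$ a matching $\alpha(\omega)$ of $G$, in such a way that the indicator function $x_e$ of the condition $e\in\alpha(\omega)$ lies in $B_1$ for every edge $e$.
\end{defn}

For such a matching the polynomials (\ref{quad}) evaluate to zero, and $\ell_v$ evaluates to the indicator that $v$ is uncovered. We call it a \emph{$d$-model} of $\PM(G)$ (respectively of $\FPHP(G)$) if $\ell_v\in J$ for all vertices (respectively all pigeons) $v$. Replacing $J$ by $J\cap B_{d'}$ gives a $d'$-model for each $1\leq d'\leq d$.

The \emph{standard filtration} for $G$ is obtained by taking $\Omega$ to be the set of all matchings. The $x_\alpha$ then form a basis of $k^\Omega$, and we let $B_i$ be spanned by those with $|\alpha|\leq i$.

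\begin{lem}\label{sound}
If $\PM(G)$ or $\FPHP(G)$ has a $d$-model then it has no refutation of degree at most $d$. The converse holds for $d\geq2$.
\end{lem}
\begin{proof}
In a derivation of degree at most $d$, any line which is multiplied by a variable evaluates into $B_{d-1}$. By induction every line evaluates into $J$, and so no line equals $1$.

For the converse take the standard filtration, and let $J$ be the image of the space of polynomials derivable in degree at most $d$. An element of $B_d$ lies in $J$ if and only if its expression in the basis $x_\alpha$ is so derivable. The required properties follow.
\end{proof}

\begin{lem}\label{product}
Given $d$-frames $(\Omega,B,J)$ and $(\Omega',B',J')$, the set $\Omega\times\Omega'$ is a $d$-frame with
$$B''_i=B_i\otimes B'_i\qquad\text{and}\qquad J''=J\otimes B'_d+B_d\otimes J'.$$
\end{lem}
\begin{proof}
The space $J''$ is the kernel of the map $B''_d\to(B_d/J)\otimes(B'_d/J')$. Hence $1\notin J''$, and
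$$J''\cap B''_{d-1}=(J\cap B_{d-1})\otimes B'_{d-1}+B_{d-1}\otimes(J'\cap B'_{d-1}).$$
Multiplication by $B_1\otimes B'_1$ takes this into $J''$. The other conditions are clear.
\end{proof}

Thus we can form the product of any finite number of $d$-frames. Note that a product of elements of $B_1$ taken from \emph{distinct} factors again lies in $B_1$. If one of these elements lies in the space $J$ of its factor, then the product lies in $J$.

\begin{cor}\label{compress}
For each $K\geq1$ there is $\gamma>0$ with the following property. If $b$ is sufficiently large, $1\leq a\leq Kb$ and $1\leq d\leq\gamma b$, then there is a graph $\Gamma$ with $a$ pigeons, $b$ holes and at most $5a$ edges such that $\FPHP(\Gamma)$ has a $d$-model.
\end{cor}
\begin{proof}
Let each pigeon choose five holes independently and uniformly. The probability that some set of $t$ pigeons has fewer than $3t$ neighbours is at most
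$$\binom at\binom{5t}{2t}(5t/b)^{2t}\leq(2400Kt/b)^t,$$
and the sum of these terms over $1\leq t\leq s=\lfloor b/(7200K)\rfloor$ is less than $1$. A set of $t$ pigeons with at most $5t$ edges and at least $3t$ neighbours has at least $t$ unique neighbours. So some outcome is an $(s,1)$-boundary expander. As the two encodings are equivalent in degree $5$, the result follows from Theorem \ref{mnthm} and Lemma \ref{sound}.
\end{proof}

\section{A translation principle for designs}\label{trans}

In this section $G=K_{m,n}$ has pigeons $X$ and holes $Y$, and $q=q(m-n)$. We will construct $d$-models for $\PM(G)$. The range $2d\leq n$, for which see also \cite{riis26}, would be enough for our later applications.

Take the standard filtration, and set $I_0=0$ and $I_d=\sum_vB_{d-1}\ell_v$. A \emph{$d$-design} is a linear form on $B_d/I_d$. Equivalently it is a function $D$ on matchings of size at most $d$ such that, whenever $|\alpha|<d$ and $v$ is not covered by $\alpha$, we have
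\begin{equation}\label{design}
D(\alpha)=\sum_eD(\alpha\cup\{e\}),
\end{equation}
where $e$ runs over the edges at $v$ which are disjoint from $\alpha$.

Introduce column vectors of indeterminates $u=(u_i)_{i\in X}$ and $v=(v_j)_{j\in Y}$, and a matrix $z=(z_{ij})$. We use the multigrading in which $u_i$, $v_j$ and $z_{ij}$ have weights $\epsilon_i$, $\epsilon_j$ and $\epsilon_i+\epsilon_j$. To a function $D$ we associate the polynomial
$$F(u,v,z)=\sum_{\alpha}D(\alpha)\prod_{ij\in\alpha}z_{ij}\prod_{i\text{ uncovered}}u_i\prod_{j\text{ uncovered}}v_j.$$
Every polynomial of weight $(1,\ldots,1)$ is of this form. We will say that a power series $F$ in $z$ over $k[u^{\pm1},v^{\pm1}]$ is \emph{$d$-invariant} if, for new vectors of indeterminates $a$ and $b$, we have
\begin{align}
F(u+a,v,z-av^T)&\equiv F(u,v,z)\pmod{(a,z)^{d+1}},\label{inv1}\\
F(u,v+b,z-ub^T)&\equiv F(u,v,z)\pmod{(b,z)^{d+1}}.\label{inv2}
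\end{align}
This depends only on the terms of degree at most $d$ in $z$.

\begin{lem}\label{invariant}
A function $D$ on matchings of size at most $d$ is a $d$-design if and only if its polynomial is $d$-invariant.
\end{lem}
\begin{proof}
The substitution in (\ref{inv1}) is a composite of substitutions each involving a single $a_i$, and these preserve the ideal $(a,z)$. So we may consider them one at a time. As $F$ is linear in $u_i$ and the $i$th row of $z$ taken together, such a substitution changes it by
$$a_i\Bigl(\partial F/\partial u_i-\sum_jv_j\,\partial F/\partial z_{ij}\Bigr).$$
This lies in $(a,z)^{d+1}$ precisely when (\ref{design}) holds at the pigeon $i$. The argument for holes is the same.
\end{proof}

Let $\RR$ be the bundle on $\PP^{m-1}$ whose fibre at $u$ consists of the linear forms vanishing on $u$, and let $\RR'$ be the corresponding bundle on $\PP^{n-1}$. Set
$$\mathcal E_d=\Sym^d(\RR\boxtimes\RR')\otimes\OO(m-d,n-d).$$
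Since $\RR\boxtimes\RR'$ is the annihilator of the matrices $av^T+ub^T$, the local sections of $\mathcal E_d$ are the forms of degree $d$ in $z$, with regular coefficients of bidegree $(m-d,n-d)$ in $(u,v)$, which are unchanged by $z\mapsto z-av^T-ub^T$.

\begin{lem}\label{kempf}
If $1\leq d\leq\lceil n/2\rceil$ then $H^1(\PP^{m-1}\times\PP^{n-1},\mathcal E_d)=0$.
\end{lem}
\begin{proof}
By the Cauchy filtration \cite[Theorem III.1.4]{abw}, $\Sym^d(\RR\boxtimes\RR')$ is filtered by the bundles $S_\lambda\RR\boxtimes S_\lambda\RR'$ for partitions $\lambda$ of $d$. Here $S_\lambda$ is the Schur functor, with $S_{(d)}=\Sym^d$. If $S_\lambda\RR'$ is non-zero then the cohomology of $S_\lambda\RR'\otimes\OO(t)$ is that of the line bundle of weight $(t,\lambda_1,\ldots,\lambda_{n-1})$ on the flag variety of ${\rm GL}_n$.

For $t\geq\lambda_1$ this weight is dominant, and there is no higher cohomology by Kempf's theorem \cite[II.4.5]{jan}. For $t=\lambda_1-1$ it pairs to $-1$ with a simple coroot, and there is no cohomology at all \cite[II.5.4]{jan}. The same holds for $\RR$. As $m-d>n-d\geq d-1\geq\lambda_1-1$, the result follows from the K\"unneth formula.
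\end{proof}

\begin{prop}\label{dense}
Suppose that $1\leq d<q$ and $d\leq\lceil n/2\rceil$. Then every $(d-1)$-design extends to a $d$-design, and $\PM(K_{m,n})$ has a $d$-model.
\end{prop}
\begin{proof}
Let $F$ be the polynomial of a $(d-1)$-design, and put $A=uv^T+z$. We first extend $F$ on the chart where $u_iv_j\neq0$. Define
$$u'_r=A_{rj}/v_j,\qquad v'_s=v_jA_{is}/A_{ij},\qquad z'=A-u'v'^T,$$
which are power series in $z$ over $k[u,v,(u_iv_j)^{-1}]$, and set $F^{ij}=F(u',v',z')$. The entries of $u'-u$, $v'-v$ and $z'$ lie in $(z)$. Applying the $(d-1)$-invariance of $F$, first with $a=u'-u$ and then with $b=v'-v$, we obtain
$$F^{ij}\equiv F\pmod{(z)^d}.$$

The substitution in (\ref{inv1}) fixes $A$ and $v$, and so fixes $F^{ij}$. That in (\ref{inv2}) fixes $A$ and multiplies $v_j$ by $c=1+b_j/v_j$. Hence it takes $(u',v',z')$ to $(c^{-1}u',cv',z')$, and multiplies $F^{ij}$ by
$$c^{n-m}=\bigl(1+(b_j/v_j)^q\bigr)^{(n-m)/q}.$$
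As $d<q$ we deduce that $F^{ij}$ is $d$-invariant.

Next we glue. Let $g^{ij}$ be the part of $F^{ij}$ of degree $d$ in $z$. It has weight $(1,\ldots,1)$, and so has bidegree $(m-d,n-d)$ in $(u,v)$. A form of degree $d$ in $z$ is $d$-invariant exactly when it is unchanged by $z\mapsto z-av^T-ub^T$. Therefore the differences $g^{ij}-g^{i'j'}$ form a \v{C}ech cocycle with values in $\mathcal E_d$.

By Lemma \ref{kempf} there are sections $h^{ij}$ of $\mathcal E_d$ on the charts such that $g=g^{ij}-h^{ij}$ is independent of $i$ and $j$. The coefficients of $g$ are global sections of $\OO(m-d,n-d)$, so $g$ is a polynomial, and $F+g$ is $d$-invariant. Conditions (\ref{inv1}) and (\ref{inv2}) are homogeneous if $a$ and $b$ have the same weights as $u$ and $v$. So we may replace $g$ by its component of weight $(1,\ldots,1)$, and Lemma \ref{invariant} gives the desired extension.

By duality we have $I_d\cap B_{d-1}=I_{d-1}$. The same holds in all smaller degrees, and hence $1\notin I_d$. As $B_1I_{d-1}\subseteq I_d$, taking $J=I_d$ gives a $d$-model.
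\end{proof}

\begin{thm}\label{exact}
Over any field, the least degree of a refutation of $\PM(K_{m,n})$ is $\min(q,\lceil n/2\rceil+1)$.
\end{thm}
\begin{proof}
Put $s=\lceil n/2\rceil$ and $t=\lfloor n/2\rfloor$. By Lemmas \ref{upper} and \ref{sound} and Proposition \ref{dense} it is enough to give a refutation of degree $s+1$. Fix $n+1$ pigeons and a set $H$ of $s$ holes, and let $y_i=\sum_{j\in H}x_{ij}$. In degree $s+1$ we can derive $y_i^2-y_i$ and every product of $s+1$ distinct $y_i$. Using the holes outside $H$, we can also derive every product of $t+1$ distinct $1-y_i$.

Call $\prod_{h=1}^r(y_{i_h}-y_{i'_h})$ an \emph{$r$-product} if its $2r$ indices are distinct. It is a combination of products of $r$ distinct $y_i$, and also of products of $r$ distinct $1-y_i$. In particular all $(t+1)$-products (if there are any) can be derived.

Suppose that $0\leq r\leq t$ and that all $(r+1)$-products have been derived. Let $P$ be an $r$-product. There are $n+1-2r\geq s+1-r$ pigeons not occurring in $P$, and we have derived $P(y_i-y_{i'})$ for any two of them. Hence in degree $s+1$ we can identify $Py_i$ with the product of $P$ and $s+1-r$ distinct such $y_{i'}$, and so derive $Py_i$. Using $t+1-r$ factors $1-y_{i'}$ we similarly derive $P(1-y_i)$, and hence $P$. By descending induction we derive the $0$-product, which is $1$.
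\end{proof}

\section{A routing principle for switching networks}\label{routing}

We wish to replace the edges of a matching by disjoint paths in a sparse network. We begin with a version of the construction in \cite{bp}.

Let $V$ and $V'$ be sets of sizes $a$ and $2a$, with $a$ even. Choose eight independent random bijections $V\times\{0,1\}\to V'$, and draw the corresponding arcs from $V$ to $V'$. The probability that there are subsets of $V$ and $V'$, each of size $a/2$, with no arc between them is at most $2^{3a}(3/4)^{8a}<1$. Thus we can choose the arcs so that
\begin{equation}\label{spread}
\text{any half of $V$ has arcs to more than three quarters of $V'$.}
\end{equation}

Let $N=2^L$ with $L\geq1$. The network $\mathcal N$ has $N$ \emph{inputs} and $N$ \emph{outputs}. For each dyadic interval $I$ of inputs take a set $V_I$ of $16|I|$ new vertices. Join the input $i$ to every vertex of $V_{\{i\}}$, and whenever $I$ is one of the two halves of $I'$ join $V_I$ to $V_{I'}$ as in (\ref{spread}). Make the same construction for the outputs with all arcs reversed, and identify the two sets of size $16N$. There are $16N(2L+1)$ internal vertices, and all in- and out-degrees are at most $16$.

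A \emph{route} for a pair $(i,j)$ is a directed path from the input $i$ to the output $j$. It meets $V_I$ once if $i\in I$, and otherwise not at all. Two routes are \emph{disjoint} if they have no vertex in common. We need a form of the non-blocking property in which several routes may be reserved for the same pair.

\begin{lem}\label{nonblock}
Let $\alpha$ be a matching between inputs and outputs, and let $w$ be a function from $\alpha$ to the non-negative integers with sum $|w|$. Then all but at most $|w|$ of the pairs $a\in\alpha$ have the following property: if $\FF$ consists of at most $2+w(b)$ routes for each $b\in\alpha\setminus\{a\}$, then some route for $a$ is disjoint from every route in $\FF$.
\end{lem}
\begin{proof}
Call a dyadic interval $I$ of inputs (or of outputs) \emph{heavy} if the sum of $w$ over the pairs with an end in $I$ exceeds $2|I|$. On each side the maximal heavy intervals are disjoint, and so have total length at most $|w|/2$. Hence at most $|w|$ pairs have an end in a heavy interval.

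Let $a=(i,j)$ be any other pair. For each dyadic $I$ containing $i$, the routes in $\FF$ use at most $4|I|$ vertices of $V_I$, which is a quarter of them. They avoid $i$ and $V_{\{i\}}$. By (\ref{spread}) and induction on $|I|$, more than half of $V_I$ can be reached from $i$ by paths avoiding $\FF$. In the same way $j$ can be reached from more than half of the middle set. Some middle vertex has both properties, which gives the required route.
\end{proof}

Let $K(\alpha)$ be the simplicial complex whose vertices are the routes for the pairs in $\alpha$, and whose faces are the sets of pairwise disjoint routes. A face contains at most one route for each pair. We use reduced homology with coefficients in $k$, so that the complex $\{\emptyset\}$ has homology in degree $-1$.

\begin{prop}\label{acyclic}
We have $\tilde H_i(K(\alpha))=0$ for all $i\leq|\alpha|-2$.
\end{prop}
\begin{proof}
We will use the following standard fact. Suppose that a complex is the union of a non-empty finite family of subcomplexes, and that for all $j\geq1$ each $j$-fold intersection has no homology in degrees at most $r-j+1$. Then the union has no homology in degrees at most $r$. (This follows from the Mayer--Vietoris sequence by induction on the number of subcomplexes.)

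Let $\beta\subseteq\alpha$, and let $\FF$ be any set of routes for pairs in $\alpha\setminus\beta$. If $\FF$ contains $f_b$ routes for $b$, set $w(b)=\max(f_b-2,0)$. Let $K(\beta,\FF)$ be the subcomplex of $K(\beta)$ induced on the routes disjoint from all those in $\FF$. We will show by induction on $|\beta|$ that it has no homology in degrees at most
$$r=|\beta|-|w|-2.$$
The case $\beta=\alpha$ and $\FF=\emptyset$ is the proposition.

If $|\beta|\leq|w|$ there is nothing to prove. Otherwise some $a\in\beta$ has the property in Lemma \ref{nonblock}. If a face $\sigma$ of $K(\beta,\FF)$ has no route for $a$, then applying this property to $\FF\cup\sigma$ shows that one can be added. Thus $K(\beta,\FF)$ is the union of the closed stars of those of its vertices which are routes for $a$.

Each star is a cone, and so has no homology. The intersection of the stars of $j\geq2$ distinct routes $P_1,\ldots,P_j$ contains no route for $a$, and equals
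$$K(\beta\setminus\{a\},\FF\cup\{P_1,\ldots,P_j\}).$$
By induction this has no homology in degrees at most
$$(|\beta|-1)-(|w|+j-2)-2=r-j+1,$$
and so we are done.
\end{proof}

A \emph{routing} of $\alpha$ is a choice of pairwise disjoint routes, one for each pair. Let $C(\alpha)$ be the space of $k$-valued functions on the routings of $\alpha$. For $\beta\subseteq\alpha$, restriction of routings induces a map $C(\beta)\to C(\alpha)$. For every matching $\alpha$ we fix a complement $P(\alpha)$ in $C(\alpha)$ to the sum of the images of the $C(\beta)$ with $\beta\subsetneq\alpha$. In particular $P(\emptyset)=k$.

\begin{cor}\label{decomp}
The natural map $\bigoplus_{\beta\subseteq\alpha}P(\beta)\to C(\alpha)$ is an isomorphism.
\end{cor}
\begin{proof}
It is surjective by induction on $|\alpha|$. The augmented cochain complex of $K(\alpha)$ has the direct sum of the $C(\beta)$ with $\beta\subseteq\alpha$ and $|\beta|=i+1$ in degree $i$. Its top cohomology is isomorphic to $P(\alpha)$, and by Proposition \ref{acyclic} it has no other cohomology. Therefore
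$$\dim P(\alpha)=\sum_{\beta\subseteq\alpha}(-1)^{|\alpha|-|\beta|}\dim C(\beta).$$
This holds for every matching, so by M\"obius inversion the two sides of our map have the same dimension.
\end{proof}

We can now prove the routing principle.

\begin{thm}\label{route}
Let $\alpha$ be a matching between the inputs and outputs of $\mathcal N$ over a $d$-frame $(\Omega,B,J)$. Then the set
$$\Omega^\sharp=\{(\omega,\rho):\omega\in\Omega,\ \rho\text{ a routing of }\alpha(\omega)\}$$
carries a $d$-frame $(\Omega^\sharp,B^\sharp,J^\sharp)$ such that
\begin{enumerate}
\item[(i)] pulling back functions takes each $B_i$ into $B_i^\sharp$, and $J$ into $J^\sharp$;
\item[(ii)] for each arc of $\mathcal N$, the indicator that $\rho$ uses this arc lies in $B_1^\sharp$.
\end{enumerate}
\end{thm}
\begin{proof}
For a matching $\beta$ let $R_\beta=x_\beta k^\Omega$, the space of functions supported where $\beta\subseteq\alpha(\omega)$. For $\nu\in C(\beta)$ and $f\in R_\beta$ define a function on $\Omega^\sharp$ by
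$$[\nu,f](\omega,\rho)=\nu(\rho|_\beta)f(\omega),$$
where the value is zero if $\beta\not\subseteq\alpha(\omega)$. Applying Corollary \ref{decomp} over each point of $\Omega$, we see that this identifies
$$k^{\Omega^\sharp}=\bigoplus_\beta P(\beta)\otimes R_\beta.$$
The summand for $\beta=\emptyset$ is the pullback of $k^\Omega$. For any subspace $U$ of $k^\Omega$ set
$$U^\sharp=\bigoplus_\beta P(\beta)\otimes(U\cap R_\beta).$$
This operation preserves inclusions and intersections, and $U^\sharp\cap k^\Omega=U$.

Suppose that $\nu\in C(\beta)$ is arbitrary and $f\in U\cap R_\beta$. Decomposing $\nu$ by Corollary \ref{decomp}, and noting that $R_\beta\subseteq R_\gamma$ for $\gamma\subseteq\beta$, we obtain
\begin{equation}\label{member}
[\nu,f]\in U^\sharp.
\end{equation}
Now take also $\nu'\in C(\beta')$ and $f'\in U'\cap R_{\beta'}$. The product $[\nu,f][\nu',f']$ is zero unless $\beta\cup\beta'$ is a matching. In that case it equals $[\nu\nu',ff']$, with $\nu\nu'\in C(\beta\cup\beta')$ and $ff'\in UU'\cap R_{\beta\cup\beta'}$. By (\ref{member}) we deduce that $U^\sharp(U')^\sharp\subseteq(UU')^\sharp$.

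It follows that the spaces $B_i^\sharp$ form a multiplicative filtration, that $1\notin J^\sharp$, and that
$$B_1^\sharp(J^\sharp\cap B_{d-1}^\sharp)\subseteq\bigl(B_1(J\cap B_{d-1})\bigr)^\sharp\subseteq J^\sharp.$$
So we have a $d$-frame satisfying (i). The indicator in (ii) is $\sum_a[\nu_a,x_a]$, where $a$ runs over all pairs and $\nu_a\in C(\{a\})$ records whether a route for $a$ uses the given arc. As $x_a\in B_1$, this lies in $B_1^\sharp$ by (\ref{member}).
\end{proof}

\section{Hard instances on sparse graphs}\label{sparse}

We first recall the usual translation from paths to matchings. Consider a directed acyclic graph $\mathcal D$ with specified \emph{sources} (having no incoming arcs) and \emph{sinks} (having no outgoing arcs), the other vertices being \emph{internal}. The bipartite graph $G(\mathcal D)$ has a pigeon $v^+$ for each non-sink and a hole $v^-$ for each non-source. It has an edge $u^+v^-$ for each arc $u\to v$, and an edge $v^+v^-$ for each internal $v$. Its defect is the number of sources minus the number of sinks.

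\begin{lem}\label{paths}
Suppose that to each point of a $d$-frame we have assigned disjoint paths in $\mathcal D$, one starting at each source (and possibly of length zero). Suppose that the indicator of each arc lies in $B_1$, and that $J$ contains
\begin{enumerate}
\item[(i)] for each non-sink $v$, the indicator that a path stops at $v$;
\item[(ii)] for each sink $v$, the indicator that no path reaches $v$.
\end{enumerate}
Then $\PM(G(\mathcal D))$ has a $d$-model.
\end{lem}
\begin{proof}
Take the edges corresponding to the arcs used, together with $v^+v^-$ for each internal $v$ which is not visited. This is a matching. The indicator of $v^+v^-$ is $1$ minus the sum of the indicators of the arcs into $v$, so lies in $B_1$. The uncovered vertices are the $v^+$ in (i) and the $v^-$ in (ii).
\end{proof}

\begin{thm}\label{bounded}
For each power $q>1$ of $p$ there is a bipartite graph $G$ of defect $q$ and maximum degree at most $17$, with $O(q\log q)$ vertices, such that the least degree of a refutation of $\PM(G)$ is exactly $q$.
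\end{thm}
\begin{proof}
Choose $N=2^L$ with $3q\leq N<6q$. Obtain $\mathcal D$ from $\mathcal N$ by keeping $3q$ inputs as sources and $2q$ outputs as sinks, and deleting the other inputs and outputs. By Proposition \ref{dense} the complete graph between sources and sinks has a $(q-1)$-model. Apply Theorem \ref{route}, and give each unmatched source a path of length zero. The non-zero indicators in (i) and (ii) of Lemma \ref{paths} are pullbacks of the $\ell_v$, so $\PM(G(\mathcal D))$ has a $(q-1)$-model. Now apply Lemmas \ref{upper} and \ref{sound}.
\end{proof}

The defect of these graphs is small compared with their number of vertices. In order to allow a linear defect we will pass the sources through a chain of expanders before routing them.

\begin{prop}\label{gadget}
For each $K\geq1$ there are $\gamma,C>0$ with the following property. If $b$ is sufficiently large, $1\leq\delta\leq Kb$, $1\leq d<q(\delta)$ and $d\leq\gamma b/\log b$, then there is a graph $G$ of defect $\delta$, with at most $b$ holes and at most $Cb$ edges, such that $\PM(G)$ has a $d$-model.
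\end{prop}
\begin{proof}
Let $N=2^L$ and $2^{r-1}N$ be the largest powers of two not exceeding $b/(100\log b)$ and $b/4$ respectively. Take disjoint sets $Z_0,\ldots,Z_r$ with $|Z_0|=N+\delta$ and $|Z_t|=2^{r-t}N$ for $t\geq1$. Then $|Z_{t-1}|\leq8(K+1)|Z_t|$ and $|Z_t|\geq N$ for all $t\geq1$. If $\gamma$ is small enough, Corollary \ref{compress} gives graphs $\Gamma_t$ with pigeons $Z_{t-1}$, holes $Z_t$ and at most $5|Z_{t-1}|$ edges, together with $d$-models of $\FPHP(\Gamma_t)$.

Form $\mathcal D$ by directing each $\Gamma_t$ towards $Z_t$, and attaching a copy of $\mathcal N$ with inputs $Z_r$. The sources are $Z_0$, and the set $Y$ of sinks consists of the outputs. Then $G=G(\mathcal D)$ has defect $\delta$ and $O(b)$ edges, and its number of holes is at most
$$b/2+16N(2L+1)+N\leq b.$$

Decreasing $\gamma$ if necessary, Proposition \ref{dense} gives a $d$-model of $\PM$ for the complete graph between $Z_0$ and $Y$. Denote its edge functions by $x_{ij}$, and its indicators of uncovered vertices by $\ell'_i$ and $\ell'_j$. For $a\in Z_t$ with $t<r$, let $\ell_a$ be the corresponding indicator for $\Gamma_{t+1}$, whose edge functions we write as $y_{aa'}$. We work over the product of these $r+1$ frames, and use the remark after Lemma \ref{product} throughout.

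At each point of this product, start at a source $i$ and follow the matchings of $\Gamma_1,\Gamma_2,\ldots$ for as long as possible. The resulting paths are disjoint. For $a\in Z_t$ let $c_{ia}$ be the indicator that the path from $i$ visits $a$. This is a sum of products of one edge function from each of the first $t$ factors. Hence the indicator $\sum_ic_{ia}y_{aa'}$ of an arc $a\to a'$ of $\Gamma_{t+1}$ lies in $B_1$.

Pair $a\in Z_r$ with $j\in Y$ if some source $i$ has its path ending at $a$ and is matched to $j$ in the complete graph. This is a matching over the product frame, as its edge functions are $\sum_ic_{ia}x_{ij}\in B_1$. Apply Theorem \ref{route}, and continue the paths along the routing. All arc indicators now lie in $B_1^\sharp$.

No path stops at an internal vertex of $\mathcal N$. The indicator that a path stops at $a\in Z_t$ is $\sum_ic_{ia}\ell_a$ if $t<r$, and $\sum_ic_{ia}\ell'_i$ if $t=r$. The indicator that a sink $j$ is not reached is
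$$\ell'_j+\sum_{i\in Z_0}\ \sum_{t<r}\ \sum_{a\in Z_t}x_{ij}c_{ia}\ell_a.$$
Each of these is a sum of products of elements of $B_1$ from distinct factors, one of which lies in the space $J$ of its factor. So they all lie in $J^\sharp$, and the result follows from Lemma \ref{paths}.
\end{proof}

\section{Size bounds for the bijective pigeonhole principle}\label{sizes}

We will now place our sparse graphs at random inside $K_{m,n}$, and match up the remaining vertices. A monomial with few variables is then likely to have low degree, while one with many variables is likely to vanish. For the latter we need

\begin{lem}\label{avoid}
Let $H$ be a set of edges of $K_{m,n}$. A uniformly random matching of size $l\geq n/2$ contains no edge of $H$ with probability at most $\exp(-|H|/(4m))$.
\end{lem}
\begin{proof}
By \cite{cll}, the permanent of a real $m\times m$ matrix is at most $m!\,m^{-m/2}$ times the product of the Euclidean lengths of its rows. Let $h_j$ be the number of edges of $H$ at the hole $j$, and condition on the set $T$ of matched holes. Consider the matrix with one row for each $j\in T$, recording the edges at $j$ which are not in $H$, and $m-l$ further rows of ones. The conditional probability is its permanent divided by $m!$, and so is at most
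$$\prod_{j\in T}(1-h_j/m)^{1/2}\leq\prod_{j\in T}\Bigl(1-\frac{h_j}{2m}\Bigr).$$
By Maclaurin's inequality the average of this over $T$ is at most $(1-|H|/(2mn))^l$, which gives the result.
\end{proof}

\begin{prop}\label{restrict}
Let $G_1,\ldots,G_s$ be graphs with at most $E$ edges each, with at most $n/2$ holes in total, and with defects summing to $m-n$. Suppose that each $\PM(G_t)$ has a $d$-model, where $d\leq n/2$. Then for all real $\tau\geq1/d$ we have
$$S(m,n)\geq\min\Bigl(\exp(\tau d),\ \frac1s\Bigl(\frac{n}{96\tau E}\Bigr)^d\Bigr).$$
\end{prop}
\begin{proof}
Add a matching $M_0$ of isolated edges to the disjoint union of the $G_t$, so as to obtain $m$ pigeons and $n$ holes. Then $|M_0|\geq n/2$. Identify the pigeons and holes with those of $K_{m,n}$ by independent uniformly random bijections.

We evaluate polynomials on the product of the $s$ frames. Send $x_e$ to its edge function if $e$ lies in some $G_t$, to $1$ if $e\in M_0$, and to $0$ otherwise, and send $\bar x_e$ to $1-x_e$. Every variable then lies in $B_1$. Each point of the frame gives a matching of $K_{m,n}$, so each axiom evaluates either to zero or to the indicator that a vertex of some $G_t$ is uncovered. Thus the axioms lie in $J$.

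If all monomials in a refutation evaluated into $B_{d-1}$, then by induction all of its lines would lie in $J$, which is impossible. So it is enough to show that a fixed monomial $\mu$ evaluates outside $B_{d-1}$ with probability at most the reciprocal of the stated minimum.

Let $H^+$ and $H^-$ be the sets of $e$ for which $x_e$ and $\bar x_e$ respectively occur in $\mu$, and let $H$ be their union. We may assume that $H^+$ is a matching, as otherwise $\mu$ evaluates to zero. Put $h=8m\tau d\geq2n$.

First suppose that $|H|>h$. Then $|H^-|\geq h-n\geq h/2$. As $\mu$ vanishes if $M_0$ contains an edge of $H^-$, Lemma \ref{avoid} shows that it is non-zero with probability at most $\exp(-\tau d)$.

Next suppose that $|H|\leq h$. The factor of $\mu$ belonging to $G_t$ is a combination of the $x_\alpha$ for matchings $\alpha\subseteq H\cap G_t$. By the definition of the product frame, $\mu$ therefore lies in $B_{d-1}$ unless some $H\cap G_t$ contains a matching of size $d$. There are at least $(mn/4)^d$ ordered matchings of size $d$ in $K_{m,n}$, and at most $E^d$ of them lie in $G_t$. So this happens with probability at most
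$$s\binom{|H|}{d}\Bigl(\frac{4E}{mn}\Bigr)^d\leq s\Bigl(\frac{3h}{d}\cdot\frac{4E}{mn}\Bigr)^d=s\Bigl(\frac{96\tau E}{n}\Bigr)^d,$$
as required.
\end{proof}

Combining this with the results of Section \ref{sparse} we obtain our main result.

\begin{thm}\label{size}
Fix $K>1$ and $0<\epsilon<1$. There are constants $c,c'>0$ such that the following hold over every field, whenever $2\leq n<m\leq Kn$ and $q=q(m-n)$.\\
(i) We have
$$2^{c\min(q,\,n/\log n)}\leq S(m,n)\leq2^{c'\min(q\log n,\,n)}.$$
(ii) If $q\leq n^{1-\epsilon}$ then
$$n^{cq}\leq S(m,n)\leq n^{c'q}.$$
\end{thm}
\begin{proof}
The upper bounds are in Lemma \ref{upper}. That lemma also gives $S(m,n)>n$, so for the lower bounds we may assume that $n$ and $q$ exceed any fixed constant. Let $\gamma$ and $C$ be the constants of Proposition \ref{gadget} for $3K$.

(i) Take $b=\lfloor n/2\rfloor$ and $d=\min(q-1,\lfloor\gamma b/\log b\rfloor)$. As $m-n\leq3Kb$, Proposition \ref{gadget} gives a single graph of defect $m-n$ to which Proposition \ref{restrict} applies with $E=Cn$. Take $\tau=1/(192C)$, which is at least $1/d$ by our assumption. Then
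$$S(m,n)\geq\min(\exp(\tau d),2^d),$$
which is of the required form.

(ii) Take $d=q-1$, and put
$$b=\lfloor n^{1-\epsilon/2}/2\rfloor\qquad\text{and}\qquad s=\min\bigl((m-n)/q,\lfloor n^{\epsilon/2}\rfloor\bigr).$$
Write $m-n=\delta_1+\cdots+\delta_s$, where the $\delta_t$ are positive multiples of $q$ which are as equal as possible. For large $n$ we have
$$\delta_t\leq q+Kn/\lfloor n^{\epsilon/2}\rfloor\leq3Kb\qquad\text{and}\qquad d\leq\gamma b/\log b.$$
Also $d<q(\delta_t)$ and $sb\leq n/2$. So we may apply Proposition \ref{restrict} to graphs of defects $\delta_t$ given by Proposition \ref{gadget}, with $E=Cb$ and $\tau=\log n$. For large $n$ we have $n/(96\tau E)\geq n^{\epsilon/3}$, and hence
$$S(m,n)\geq\min\bigl(n^d,\,n^{\epsilon d/3-\epsilon/2}\bigr).$$
This is at least $n^{\epsilon q/6}$ once $q\geq5$.
\end{proof}

\begin{cor}
A family of bijective pigeonhole principles with $m=O(n)$ has polynomial size PCR refutations if and only if $q(m-n)$ is bounded. In characteristic $p>0$, if $n$ is a power of $p$ then $S(2n,n)\geq2^{\Omega(n/\log n)}$.
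\end{cor}
\begin{proof}
Apply Theorem \ref{size}(ii) when $q\leq\sqrt n$, and Theorem \ref{size}(i) otherwise.
\end{proof}

When $q$ is close to $n$ the exponents in our upper and lower bounds still differ by a factor of $\log n$. This factor is the depth of the network $\mathcal N$. A network of bounded degree which routes all $N!$ permutations must have $\Omega(N\log N)$ arcs, so it cannot be removed merely by choosing a better network. This suggests

\begin{qn}
In characteristic $p>0$, is $S(2n,n)=2^{\Theta(n)}$ when $n$ is a power of $p$? Can the graphs in Theorem \ref{bounded} be chosen with $O(q)$ vertices?
\end{qn}

\end{document}
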